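\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Or}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\Fl}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}
\title[The Shafarevich conjecture for fibred varieties]{The Shafarevich conjecture for towers of curves with singular fibres, and for varieties whose Albanese fibres are curves}
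\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Shafarevich finiteness conjecture, in every bounded family and in every dimension, for two classes of canonically polarised varieties whose Albanese morphism need not be generically finite. The first contains all varieties birational to a tower of fibrations in curves of genus at least two, with arbitrary singular fibres. The second consists of all varieties whose general Albanese fibre has dimension at most one. Both results come from a rigidity theorem: over a base with dense integral points, the summands of a direct image to an abelian variety can only move by translations. We obtain it by applying the method of Lawrence and Venkatesh to cohomology with rank one coefficients, regarded as a function of the character. No monodromy group has to be computed, and no numerical condition is needed.
\end{abstract}
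\maketitle

\section{Introduction}

Let $K$ be a number field, $\Sigma$ a finite set of places of $K$, and $\Or$ the ring of $\Sigma$-integers. A smooth projective variety over $K$ is \emph{canonically polarised} if its canonical sheaf $\omega$ is ample. It has \emph{good reduction} if it has a smooth projective model over $\Or$ on which $\omega$ remains ample. The Shafarevich conjecture, in the form given in \cite{JL}, predicts that only finitely many such varieties have a given Hilbert polynomial. For curves this is a theorem of Faltings \cite{Fal83}.

There have been two approaches to irregular varieties of higher dimension. Javanpeykar \cite{Jav} and Nagamachi--Takamatsu \cite{NT} treat towers of \emph{smooth} families of curves, by reduction to Faltings' theorem. The other approach is the $p$-adic period method of Lawrence--Venkatesh \cite{LV}. Lawrence--Sawin \cite{LS} applied it to hypersurfaces in abelian varieties. Kr\"amer--Maculan \cite{KM1, KM2}, building on the monodromy theorems of \cite{JKLM}, applied it to varieties whose Albanese morphism is an embedding or is unramified, under positivity and numerical conditions. The first approach does not allow singular fibres, and the second has required the Albanese morphism to be finite.\medskip

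We consider the following two conditions on a smooth projective variety $X$.
\begin{enumerate}
\item[(T)] Every irreducible subvariety of positive dimension through a very general point of $X_\C$ has, after resolution, a non-surjective Albanese morphism.
\item[(C)] The general fibre of the Albanese morphism of $X$ has dimension at most one.
\end{enumerate}
Condition (T) holds whenever there is a \emph{tower} of dominant rational maps
$$X=X_k\dashrightarrow X_{k-1}\dashrightarrow\cdots\dashrightarrow X_0=\mathrm{point}$$
whose general fibres are birational to curves of genus at least two, or more generally to subvarieties of general type of abelian varieties. Indeed, a subvariety as in (T) then dominates a subvariety of one of these fibres which has positive dimension and is of general type. The Albanese image of $X$ may be a curve, whatever the dimension of $X$. Condition (C) imposes nothing on the Albanese image, which may be an abelian variety.

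\begin{thm}\label{thm: main}
Let $T$ be a quasi-projective $\Or$-scheme and $\X\to T$ a smooth projective morphism with geometrically connected fibres. For $t\in T(\Or)$, write $X_t$ for the fibre over $K$.
\begin{enumerate}
\item[(i)] The $X_t$ which satisfy {\rm (T)} fall into finitely many birational classes over $\Qb$.
\item[(ii)] If $\omega_{\X/T}$ is relatively ample, the $X_t$ which satisfy {\rm (T)} or {\rm (C)} fall into finitely many isomorphism classes over $K$.
\end{enumerate}
\end{thm}

Enlarging $\Sigma$ so that $\Or$ is principal, and applying this to a Hilbert scheme, we obtain:

\begin{cor}\label{cor: main}
Fix a polynomial $h$ and an integer $m\geq 2$. Up to $K$-isomorphism, there are finitely many varieties with Hilbert polynomial $h$ which satisfy {\rm (T)} or {\rm (C)} and have a smooth projective model over $\Or$ on which $\omega^{\otimes m}$ is very ample.
\end{cor}

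\subsection{Contents}
In \S\ref{sec: dense} we reduce to showing that a family is isotrivial if its base is \emph{arithmetically dense}, that is, has a Zariski dense set of integral points. Sections \ref{sec: twisted}--\ref{sec: rigid} prove a rigidity theorem which makes no assumption on the geometry of the fibres. Call a projective morphism $\pi:\X\to T$ of smooth varieties \emph{cohomologically smooth} if the sheaves $R^i\pi_*\C$ are local systems. For an abelian variety $A$ and a morphism $a:T\to A$, let $\tau_a(x,t)=(x+a(t),t)$. Call a perverse sheaf on $A\times T$ \emph{elementary} if, over a finite \'etale cover of $T$, it is a direct sum of sheaves
\begin{equation}\label{eq: elementary}
\tau_a^*(P_0\boxtimes W)[\dim T]\ ,
\end{equation}
where $P_0$ is a simple perverse sheaf on $A$ and $W$ is a local system on the cover.

\begin{thm}\label{thm: rigid}
Let $T$ be arithmetically dense, $\pi:\X\to T$ cohomologically smooth, and $\alpha:\X\to A$ a morphism. Let $P$ be a simple perverse sheaf which is, up to shift, a summand of $R(\alpha,\pi)_*\C$.
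\begin{enumerate}
\item[(i)] If $P|_{A\times\{t\}}$ has non-zero Euler characteristic for general $t$, then $P$ is elementary.
\item[(ii)] If $\pi$ is smooth and the support of $P$ dominates $T$, then $P$ is elementary.
\end{enumerate}
\end{thm}

In \S\ref{sec: towers} we treat (T) by applying part (i) repeatedly. The fibres of the $X_t$ over a fixed point of the Albanese image do not form a smooth family over $T$, but the theorem shows that they form a cohomologically smooth one, to which it applies again. In \S\ref{sec: curves} we treat (C). There, different summands may move by different translations. We descend the family to an abelian variety and conclude by hyperbolicity. The ramification of the Torelli map along the hyperelliptic locus obstructs this descent, and we remove the obstruction using the Ceresa cycle.

\subsection{Example}
Let $C$ be a curve of genus at least two. Let $X$ be the cover of $C\times(\Pro^1)^{n-1}$ defined by
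$$y_1^2=f_1(c,x_1)\ ,\quad y_2^2=f_2(c,x_1,x_2)\ ,\quad\ldots\ ,\quad y_{n-1}^2=f_{n-1}(c,x_1,\ldots,x_{n-1})\ ,$$
where the $f_k$ have large even degrees and define smooth divisors with normal crossings. Then $X$ is canonically polarised and satisfies (T), and its Albanese image is $C$. It has good reduction as soon as these divisors stay smooth and transversal modulo the primes outside $\Sigma\cup\{2\}$. This does not prevent the critical values of $X\to C$ from colliding modulo such primes. Nor does it prevent the fibre over a fixed point of $C$ from having bad reduction. Faltings' theorem therefore does not apply directly to the fibres, even for $n=2$.

\subsection{Comments}
\subsubsection{Earlier methods}
Comparing Faltings' finiteness lemma with a $p$-adic period map, and using purity to control non-semisimple representations, are ideas of \cite{LV}. Twisting by torsion characters which lie in long Frobenius orbits, and detecting invariants by constant perverse subsheaves, are ideas of \cite{LS}; see also \cite{JKLM}. Here the computation of monodromy groups is replaced by a dichotomy on the dependence of the monodromy on the character, and only the sign of the weight inequality is used.

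\subsubsection{Limitations}
The integer $m$ in Corollary \ref{cor: main} serves only to bound the family in mixed characteristic. For surfaces one can always take $m=5$ \cite{Eke}, and (C) then just says that $X$ is irregular. The proof is ineffective, and it says nothing about varieties with trivial Albanese variety.

\subsubsection*{Convention}
From now on varieties are defined over $\Qb\subset\C$ unless stated otherwise, and sheaves and fundamental groups refer to their complex points. We write $\Pi(A)$ for the torus of characters $\chi:\pi_1(A)\to\C^\times$, and $L_\chi$ for the corresponding local system and its pullbacks.

\section{Bases with dense integral points}\label{sec: dense}

\subsection{Consequences of Faltings' theorems}

\begin{defn}
A smooth connected quasi-projective variety $T$ is \emph{arithmetically dense} if it has a model over some ring $\Or$ whose $\Or$-points are Zariski dense.
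\end{defn}

We shall enlarge $K$ and $\Sigma$ freely. A \emph{cover} of $T$ means a connected finite \'etale cover. It is again arithmetically dense, by the theorems of Chevalley--Weil and Hermite.

\begin{lem}\label{lem: Faltings}
Let $T$ be arithmetically dense.
\begin{enumerate}
\item If $U$ is smooth and connected, a polarised abelian scheme on $U\times T$ is pulled back from $U$ after passing to a cover of $T$.
\item The image of a morphism from $T$ to an abelian variety is dense in a translate of an abelian subvariety.
\item There is no dominant morphism from $T$ to the complement of a non-zero effective divisor in an abelian variety.
\end{enumerate}
\end{lem}

\begin{proof}
After passing to a cover of $T$, the $3$-torsion in (1) is trivial on $U'\times T$ for a Galois cover $U'$ of $U$. For $u\in U'(\Qb)$, the fibres at the integral points of $\{u\}\times T$ have good reduction outside a fixed finite set of places, so they are finite in number \cite{Fal83}. The map to the fine moduli space is therefore constant on $\{u\}\times T$. It factors through $U'$, and (1) follows by descent. Part (2) is \cite{Fal94}. In (3), the divisor is pulled back from an ample divisor on a non-zero quotient, whose complement has finitely many integral points \cite[Corollary 6.2]{Fal91}.
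\end{proof}

We use two extension properties without further comment. A rational section of a polarised abelian scheme over a smooth variety is regular. A polarised abelian scheme on a dense open subset of a smooth variety extends as soon as its local system $H_1$ does \cite[\S4]{Gro}.

\subsection{Reduction to isotriviality}
Theorems \ref{thm: towers} and \ref{thm: curves} below state that over an arithmetically dense base, the general fibres of a family of type (T), or of a canonically polarised family of type (C), are birational to each other.

\begin{proof}[Proof of Theorem \ref{thm: main}, assuming Theorems \ref{thm: towers} and \ref{thm: curves}]
Take an irreducible component of the Zariski closure of the set of points under consideration, and a projective resolution of it. By properness, those points which lie outside a proper closed subset lift to integral points of the resolution, which is therefore arithmetically dense. Noetherian induction gives (i). It also gives (ii) over $\Qb$, since birational canonically polarised varieties are isomorphic.

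It remains to bound the $K$-forms with good reduction of one fibre $X$. Enlarge $\Sigma$ so that the automorphism scheme of its model is unramified. The scheme of isomorphisms with the model of any other such form is finite \cite{MM} and unramified over $\Or$. By Hermite's theorem all these forms split over one number field, so they are finite in number.
\end{proof}

\section{Twisted cohomology as a function of the character}\label{sec: twisted}

Let $\pi:\X\to T$ be cohomologically smooth, with general fibres of dimension at most $n$, and let $\alpha:\X\to A$ be a morphism. The fibres need not be connected. Let $T^\circ\subset T$ be the open set over which $\pi$ is smooth. Write $\Pi=\Pi(A)$, a torus of dimension $r=2\dim A$ defined over $\Q$, and
$$V_\chi=\bigoplus_i R^i\pi_*L_\chi\ .$$
On $T^\circ$ this is a local system, whose rank is bounded by a constant $d_0$ independent of $\chi$. It is semisimple if $\chi$ has finite order \cite[4.2.6]{Del}.

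\subsection{Characters congruent to the trivial one}
Let $\X_N\to\X$ be the pullback of $[N]:A\to A$, and let $\pi_N:\X_N\to T$ be the projection.

\begin{lem}\label{lem: ell}
There is a prime $\ell$ such that $\pi_N$ is cohomologically smooth for every power $N$ of $\ell$. In particular, $V_\chi$ is a local system on $T$ for all $\chi\in\Pi[\ell^\infty]$.
\end{lem}

\begin{proof}
The cones of the specialisation maps of the constructible complex $R\pi_*\Z$ are killed by some integer. For $\ell$ prime to it, $R\pi_*\mathbb F_\ell$ has locally constant cohomology. Since $\X_N\to\X$ is a torsor under an $\ell$-group, the direct image of $\mathbb F_\ell$ on $\X$ is a successive extension of constant sheaves. Thus the cones of the specialisation maps of $R\pi_{N*}\Z$, which have finitely generated cohomology, vanish modulo $\ell$. Hence they vanish rationally.
\end{proof}

We fix such an $\ell$. Note that $\Pi[\ell^\infty]$ is Zariski dense in $\Pi$.

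\subsection{The generic representation}
Cohomology with coefficients in the generic character is a representation of $\pi_1(T^\circ)$ over $\Q(\Pi)$, which specialises to $V_\chi$ on a dense open set of $\chi$. By Lemma \ref{lem: ell} it factors through $\Gamma=\pi_1(T)$. Semisimplify it, and pass to a cover of $T$ so that the Zariski closure $G$ of its image is connected. Then $G$ is reductive, and it is split over a finite extension of $\Q(\Pi)$. We obtain a dense open set $\Pi^\circ\subset\Pi$, a finite \'etale cover $\Pi'\to\Pi^\circ$ which is irreducible over $\Q$, and a homomorphism
$$\rho:\Gamma\longrightarrow G(\Or(\Pi'))\ .$$
After shrinking $\Pi^\circ$, its value $\rho_z$ at any $z\in\Pi'(\C)$ above a torsion point $\chi$ is the monodromy of $V_\chi$.

Let $\rho_i$ be the projections of $\rho$ to the simple factors $G_i$ of the adjoint group, and set
$$\theta_i(\gamma)=\operatorname{tr}\Ad\rho_i(\gamma)\ \in\ \Or(\Pi')\ .$$
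We may assume that $\rho_{i,z}$ has Zariski dense image for all $z$. Indeed, irreducibility of $\Ad\rho_{i,z}$ is an open condition, and it forces the image to be dense or finite. By Jordan's theorem a finite image satisfies a law $[x^e,y^e]=1$ with $e$ fixed, and this law fails on a dense open set.

\begin{defn}
The factor $G_i$ is \emph{mobile} if $\theta_i(\gamma)$ is transcendental over $\Q$ for some $\gamma\in\Gamma$.
\end{defn}

\begin{lem}\label{lem: no mobile}
If no factor is mobile, then the irreducible summands of the $V_\chi$, for $\chi\in\Pi^\circ\cap\Pi[\ell^\infty]$, are finite in number up to twisting by characters of $\Gamma$.
\end{lem}

\begin{proof}
The representations $\Ad\rho_{i,z}$ fall into finitely many isomorphism classes. By Goursat's lemma, two Zariski dense homomorphisms to $G_i$ with isomorphic adjoint representations differ by an automorphism of $G_i$. So the projections of the $\rho_z$ to the adjoint group of $G$ fall into finitely many conjugacy classes. Two homomorphisms with the same projection differ by a homomorphism to the centre, which acts by a character on each irreducible representation of $G$.
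\end{proof}

\subsection{Mobile factors give independent monodromy}
Let $N$ be a power of $\ell$, and let $\HH=\bigoplus_iR^i\pi_{N*}\Q$, so that $\HH_\C=\bigoplus_{\chi\in\Pi[N]}V_\chi$. Let $\g$ be the Lie algebra of its algebraic monodromy group. It is semisimple, and on $T^\circ$ it is a subvariation of Hodge structure of weight zero of $\operatorname{End}\HH$ \cite[\S4.2]{Del}. Write $\g_\C=\bigoplus_{j\in J}\g_j$ as a sum of simple ideals. Each has dimension at most $d_0^2$ and Hodge weights in $[-n,n]$.

The \emph{support} $S(j)\subset\Pi[N]$ is the set of $\chi$ such that $\g_j$ acts non-trivially on $V_\chi$. At most $d_0$ ideals act on a given $V_\chi$, so
\begin{equation}\label{eq: supports}
\sum_{j\in J}|S(j)|\leq d_0N^r\ .
\end{equation}
We call $j$ \emph{non-compact} if the parabolic subalgebra $F^0\g_j$ is not all of $\g_j$.

\begin{lem}\label{lem: mobile}
Suppose that some factor is mobile. Then there are constants $c>0$ and $u_0$ with the following property. For all integers $u\geq u_0$ and $f\geq1$, and all sufficiently large $N$, at least $cN^r$ characters $\chi\in\Pi[N]$ lie in the support of a non-compact $j$ such that
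$$\chi^{u^k}\notin S(j)\qquad\hbox{ for }\quad 1\leq k\leq f\ .$$
\end{lem}

\begin{proof}
Let $\theta_i(\gamma_1)$ be transcendental. If $z$ lies above a torsion point, the $\theta_i(\gamma)(z)$ are algebraic integers in the number field $\Q(z)$. If all their conjugates were bounded by $\dim G_i$, they would be finite in number, and the irreducible representation $\Ad\rho_{i,z}$ would have finite image. So there are $\gamma_0\in\Gamma$ and a non-empty open subset $\Omega$ of the torus of unitary characters, such that each $\chi\in\Omega$ has a lift $z$ with
\begin{equation}\label{eq: unbounded}
|\theta_i(\gamma_0)(z)|>\dim G_i\ .
\end{equation}
For $\chi\in\Omega\cap\Pi[N]$, let $j$ be the ideal which maps isomorphically to $\operatorname{Lie}G_i$ under $\rho_{i,z}$. As a representation of $\Gamma$, it is $\Ad\rho_{i,z}$. It is non-compact, since otherwise its Hodge metric would be flat, contrary to \eqref{eq: unbounded}.

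Suppose that $\chi^m\in\Pi^\circ\cap S(j)$, and let $z'$ lie above $\chi^m$. Then $\g_j$ also maps isomorphically to some $\operatorname{Lie}G_{i'}$ under $\rho_{i',z'}$, and so
\begin{equation}\label{eq: traces}
\theta_i(\gamma_1)(z)=\theta_{i'}(\gamma_1)(z')\ .
\end{equation}
Consider the height of algebraic functions on $\Pi$ relative to the embedding $\Pi\subset\Pro^r$. It vanishes only on constants, and pulling back by $\chi\mapsto\chi^m$ multiplies it by $m$. So there is $u_0$ such that for $m\geq u_0$, no conjugate of $\theta_i(\gamma_1)$ is a pullback of any $\theta_{i'}(\gamma_1)$. For such $m$, equation \eqref{eq: traces} confines $\chi$ to a proper closed subset of $\Pi$, and so does the condition $\chi^m\notin\Pi^\circ$. These subsets contain $O(N^{r-1})$ points of $\Pi[N]$. Apply this to $m=u,\ldots,u^f$, and take for $c$ half the Haar measure of a ball in $\Omega$.
\end{proof}

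\section{$p$-adic periods}\label{sec: padic}

We keep the notation of \S\ref{sec: twisted}. This section is devoted to the following statement.

\begin{prop}\label{prop: LV}
If $T$ is arithmetically dense, then no factor is mobile.
\end{prop}

Suppose on the contrary that there is a mobile factor, so that $\dim T>0$. We may assume that $K$ is Galois over $\Q$, that everything is defined over $\Or$, and that $T$, $A$ and $\X|_{T^\circ}\to T^\circ$ are smooth over $\Or$, with $T^\circ$ dense in every fibre of $T$. Set
$$c_1=\frac{c}{d_0}\ ,\qquad c_2=\frac{c_1}{[K:\Q](1+nd_0^2)}\ ,\qquad\hbox{ and choose $f$ with }\quad c_2f\geq d_0^4+\dim T\ .$$

\subsection{Choice of a prime}
The Galois image on the $\ell$-adic Tate module of an abelian variety over $K$ contains an open subgroup of the homotheties \cite{Bog}. Apply this to the product of the conjugates of $A$, and choose an integer $u\geq u_0$ in that subgroup. Fix $N$ as in Lemma \ref{lem: mobile}. By Chebotarev's theorem there is an odd prime $p\neq\ell$, prime to $\Sigma$ and split in $K$, such that the Frobenius at every $v\mid p$ acts on $A[N]$ as multiplication by $u$.

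Call $j$ \emph{long} if $S(j)$ is not stable under $\chi\mapsto\chi^{u^k}$ for any $1\leq k\leq f$. Lemma \ref{lem: mobile} gives
\begin{equation}\label{eq: long}
\sum_{j\ \text{long, non-compact}}|S(j)|\geq cN^r\ .
\end{equation}
Being long, and the size of the support, are unaffected by automorphisms of the group $A[N]$.

\subsection{Realisations of the monodromy algebra}
Let $t\in T^\circ(K)$. Write $H_t$ for the \'etale cohomology of the fibre of $\X_N$ with coefficients in $\Qb_p$, and $\g_t\subset\operatorname{End}H_t$ for the geometric monodromy algebra. The Galois group $G_K$ acts on $\g_t$, which is pure of weight zero. It permutes the simple ideals, compatibly with its action on their supports.

On a cover of $T^\circ$ where the monodromy group is connected, $\g$ is the annihilator of the invariants in the tensor powers of $\HH$. By the theorem of the fixed part \cite[4.1.1]{Del}, these invariants are the restrictions of the cohomology classes on smooth compactifications of the fibre powers of $\X_N$. This description makes sense in every realisation and is respected by the comparison isomorphisms. It defines a flat bundle of Lie algebras $\g_{\mathrm{dR}}$ on $T^\circ_K$, which is the monodromy algebra for every complex embedding of $K$, and whose fibre at $t$ corresponds to $\g_t$ under the $p$-adic de Rham comparison.

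Fix $v\mid p$. The $p$-adic local system $\HH$ is crystalline on the generic fibre of the $v$-adic completion of $T^\circ$, by the relative comparison theorem \cite{TT}. A local system on the generic fibre of a smooth $p$-adic formal scheme is crystalline as soon as it is so at the generic points of the special fibre \cite{Moon}. Hence $\HH$ and $\g$ are crystalline on the generic fibre of the completion of $T$. (This step is not needed when $\pi$ is smooth.) The associated filtered $F$-isocrystals compute the functor $\mathbf D_v=D_{\mathrm{cris}}$ at each point of $T(\Or_v)$. Over $T^\circ$ their underlying filtered connections are the Gauss--Manin connections \cite{Scholze}.

On a residue disc $\mathbb D\subset T(\Or_v)$, horizontal sections trivialise these isocrystals. Extending scalars to $\Qb_p$, we obtain a Lie algebra $\dd=\bigoplus\dd_j$ with a Frobenius automorphism $\varphi$, and an analytic period map
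$$\Phi:\mathbb D\longrightarrow\Fl=\prod_j\Fl_j\ ,\qquad t\mapsto F^0_t\dd\ .$$
Here $\Fl_j$ is a conjugacy class of parabolic subalgebras of $\dd_j$, which has positive dimension exactly when $j$ is non-compact. For $t\in\mathbb D\cap T^\circ(K)$ we have $\mathbf D_v(\g_t)=\dd$, and the tensor functor $\mathbf D_v$ matches the simple ideals of $\g_t$ with those of $\dd$. It preserves supports up to an automorphism of $A[N]$. We call an ideal of $\g_t$ \emph{non-compact at $v$} if the corresponding ideal of $\dd$ is non-compact. Since $\g_{\mathrm{dR}}$ is defined over $K$, inequality \eqref{eq: long} holds at every $v$.

Finally, $\varphi$ acts on supports by $\chi\mapsto\chi^{u^{\pm1}}$. Therefore \emph{every long ideal lies in a $\varphi$-orbit of length greater than $f$}.

\begin{lem}\label{lem: AS}
If $Z\subset\Fl$ is Zariski closed of codimension at least $\dim T$, then $\Phi^{-1}(Z)$ is not Zariski dense in $T$.
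\end{lem}

\begin{proof}
We argue as in \cite[\S9]{LV}. The set $\Phi^{-1}(Z)$ is an analytic subset of an affinoid polydisc, so it has finitely many irreducible components. Suppose that one is Zariski dense, and choose a point $x\in T^\circ(\Qb_p)$ on it. The formal germ of $\Phi$ at $x$ depends only on the Gauss--Manin connection. Under an isomorphism $\Qb_p\simeq\C$ it therefore becomes the formal germ of the complex period map of $\g$, for some embedding of $K$. The target $\Fl$ is the orbit of the Hodge filtration under the connected monodromy group. The complex analytic preimage of $Z$ then has a Zariski dense component. But by the Ax--Schanuel theorem \cite[Theorem 1.1]{BT}, a component of that preimage whose codimension in $T$ is smaller than $\operatorname{codim}Z$ lies in a proper algebraic subvariety.
\end{proof}

\subsection{Proof of Proposition \ref{prop: LV}}
There are finitely many pairs $(v,\mathbb D)$. By Lemma \ref{lem: AS}, it suffices to find for each pair finitely many closed subsets of $\Fl$ of codimension at least $\dim T$, such that every $t\in T(\Or)\cap T^\circ(K)$ is mapped into one of them for some $v$.

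Fix $v_0\mid p$. For a given $t$, the size of the support is constant on $G_K$-orbits of ideals. By \eqref{eq: supports} and \eqref{eq: long}, there is an orbit $J_0$ of long ideals, of which a proportion at least $c_1$ is non-compact at $v_0$. Let $\mathfrak h\subset\g_t$ be the sum of these ideals.

\medskip\noindent\emph{First case: $G_K$ stabilises a proper parabolic subalgebra $\mathfrak p=\bigoplus\mathfrak p_j$ of $\mathfrak h$.}
By transitivity every $\mathfrak p_j$ is proper. Let $\mathfrak u=\bigoplus\mathfrak u_j$ be the nilradical. We use the same letters for the images under $\mathbf D_v$, and let $w(v,j)$ be the sum of the Hodge weights of $\mathfrak u_j$ at $v$. The transfer of $\det\mathfrak u$ to $G_\Q$ is a de Rham character, so it is a power of the cyclotomic character up to finite order. It has weight zero, and hence
\begin{equation}\label{eq: purity}
\sum_{v\mid p}\ \sum_{j\in J_0}w(v,j)=0\ .
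\end{equation}
We always have $w(v,j)\leq nd_0^2$, and $w(v,j)=0$ if $j$ is compact at $v$. Call $(v,j)$ \emph{special} if $j$ is non-compact at $v$ and $\mathfrak p_j+F^0\dd_j\neq\dd_j$.

If $j$ is non-compact at $v$ and $(v,j)$ is not special, then $\mathfrak p_j$ and $F^0\dd_j$ contain opposite Borel subalgebras. The Hodge filtration is then given by a non-zero dominant coweight, while $\mathfrak u_j$ is a sum of negative root spaces which includes the lowest one. Therefore $w(v,j)\leq-1$.

By \eqref{eq: purity}, there are at least $c_1|J_0|/(1+nd_0^2)$ special pairs. So for some $v$, there is a $\varphi$-orbit $O\subset J_0$ with a subset $O'$ of at least $c_2|O|\geq c_2f$ special elements. The family $(\mathfrak p_j)_{j\in O}$ is $\varphi$-stable. It is thus determined by one of its members, and it varies in a variety of dimension at most $d_0^2$. For a fixed family, each $j\in O'$ imposes a proper closed condition on the factor $\Fl_j$. Hence $\Phi(t)$ lies in a closed subset of codimension at least $c_2f-d_0^2\geq\dim T$, which depends only on $v$, $\mathbb D$, $O$ and $O'$.

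\medskip\noindent\emph{Second case: there is no such parabolic subalgebra.}
The Zariski closure of the image of $G_K$ in $\operatorname{Aut}\mathfrak h$ is then reductive, since a non-trivial unipotent radical would determine a stable proper parabolic subalgebra \cite{BoT}. So $\mathfrak h$ is a semisimple representation.

The sheaf $\HH$ is lisse on $T$ over $\Or[1/M]$ for some $M$. Thus $H_t$ is unramified outside $\Sigma$ and $M$, and its Frobenius trace at any other place depends only on the reduction of $t$. By Faltings' lemma, its semisimplification is determined by the traces at a fixed finite set of places \cite[\S5]{Fal83}, so it has finitely many possibilities. By Hermite's theorem the same is true of the $G_K$-set $J_0$. The representation of the stabiliser of $j\in J_0$ on the corresponding ideal is semisimple, with constituents from a finite list. Hence the representation $\mathfrak h$, together with its decomposition indexed by $J_0$, has finitely many possible isomorphism classes.

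At $v_0$ there is a $\varphi$-orbit $O\subset J_0$ with at least $c_1f$ non-compact elements. For given $\mathbb D$ and $O$, the previous paragraph shows that $(F^0_t\dd_j)_{j\in O}$ lies in finitely many orbits of the centraliser of $\varphi$ in $\prod_{j\in O}\mathrm{GL}(\dd_j)$. An element of this centraliser is determined by one of its components, so the centraliser has dimension at most $d_0^4$. Hence $\Phi(t)$ lies in one of finitely many closed subsets of codimension at least $c_1f-d_0^4\geq\dim T$. \qed

\section{Rigidity of direct images}\label{sec: rigid}

We now prove Theorem \ref{thm: rigid}. Besides the decomposition theorem \cite[6.2.5]{BBD}, we use the following facts about an abelian variety $A$ \cite{KW}, \cite[Theorems 2.2, 4.1 and 5.1]{Sch}.
\begin{enumerate}
\item[(V1)] If $Q$ is perverse and $\chi$ is general, then $H^k(A,Q\otimes L_\chi)=0$ for $k\neq0$. The dimension of $H^0$ is the Euler characteristic of $Q$.
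\item[(V2)] For a constructible complex $Q$, the set of $\chi$ with $H^k(A,Q\otimes L_\chi)\neq0$ is a finite union of translates of tori $\Pi(A')$, where $A'$ is a quotient abelian variety of $A$.
\item[(V3)] If $Q$ is simple, perverse and of geometric origin, there are a torsion character $\chi_0$, a quotient $q:A\to A/A_0$ by an abelian subvariety, and a simple perverse sheaf $Q'$ of positive Euler characteristic, such that $Q\otimes L_{\chi_0}\simeq q^*Q'[\dim A_0]$.
\end{enumerate}
In particular, if the sheaf $Q$ in (V3) has Euler characteristic zero, its support is stable under a non-zero abelian subvariety.

\begin{proof}[Proof of Theorem \ref{thm: rigid} (i)]
Let $d=\dim T$. Over a Galois cover of $T$, the sheaf $P$ is a sum of conjugate simple sheaves. It is therefore enough to find, over some cover, one simple summand of the form \eqref{eq: elementary}. We pass to covers freely.

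The complex $R\pr_{T*}(P\otimes L_\chi)$ is a summand of a shift of $R\pi_*L_\chi$, so its cohomology is locally constant on $T^\circ$. By (V1), for general $\chi$ it equals $V_\chi(P)[d]$ there, for a non-zero summand $V_\chi(P)$ of $V_\chi$. By Proposition \ref{prop: LV} and Lemma \ref{lem: no mobile}, there is an irreducible local system $W$ on $T$ such that
$$W\otimes\lambda_\chi\subset V_\chi(P)$$
for a Zariski dense set of $\chi$, where each $\lambda_\chi$ is a character of $\pi_1(T)$.

Let $\overline T$ be a smooth projective compactification of $T$. Extend $\X$ to a proper scheme over $\overline T$ on which $\alpha$ is still a morphism. Along a disc transversal to a boundary divisor, the nearby cycles of $L_\chi$ are those of $\C$ tensored with $L_\chi$. The eigenvalues of the local monodromy of $V_\chi$ therefore lie in a finite set independent of $\chi$. So the $\lambda_\chi$ lie in finitely many cosets of $\Pi(\Alb\overline T)$. After twisting $W$ and passing to a smaller Zariski dense set of $\chi$, we may assume that they lie in $\Pi(\Alb\overline T)$.

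Consider the locus of $(\chi,\psi)\in\Pi(A\times\Alb\overline T)$ where
$$H^{-d}(A\times T^\circ,\,P\otimes W^\vee\otimes L_\chi\otimes L_\psi)\neq0\ .$$
For general $\chi$, this group is $H^0(T^\circ,V_\chi(P)\otimes W^\vee\otimes L_\psi)$, which is non-zero for only finitely many $\psi$. So the locus has a component which is dominant and generically finite over $\Pi(A)$. Apply (V2) to the direct image of $P\otimes W^\vee$ on $A\times\Alb\overline T$. It shows that this component is $(\chi_1,\psi_1)\cdot\Pi(A')$ for a quotient
$$q_1+q_2:A\times\Alb\overline T\longrightarrow A'$$
in which $q_1$ is an isogeny. After passing to a cover of $T$, there is a morphism $a:T\to A$ with $q_1\circ a=q_2\circ\mathrm{alb}$. Set
$$Q=\tau_{a*}(P\otimes W^\vee\otimes L_{\chi_1}\otimes L_{\psi_1})|_{A\times T^\circ}\ .$$
Then $H^{-d}(A\times T^\circ,Q\otimes L_\chi)\neq0$ for all $\chi$. By (V1), the lowest perverse cohomology sheaf $Q_0={}^p\!H^{-d}R\pr_{A*}Q$ is non-zero, and adjunction gives a non-zero map $\pr_A^*Q_0[d]\to Q$. Undoing the twists, we obtain a non-zero map $\tau_a^*(Q_0'\boxtimes W')[d]\to P$ over $T^\circ$, where $Q_0'$ is perverse and $W'$ is a local system on $T$. The simple constituents of its source have the form \eqref{eq: elementary}. So a simple summand of $P$ has this form over $T^\circ$, and hence over $T$ by intermediate extension.
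\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rigid} (ii)]
Apply (V3) to a simple constituent of a general fibre of $P$, and let $e=\dim A_0$. The sheaf
$$P'={}^p\!H^{-e}R(q\times\mathrm{id})_*(P\otimes L_{\chi_0})$$
has general fibre of non-zero Euler characteristic. The adjunction map $(q\times\mathrm{id})^*P'[e]\to P\otimes L_{\chi_0}$ is injective \cite[4.2.6]{BBD}, so it is an isomorphism, and $P'$ is simple. If $\chi_0^N=1$, then $P'$ is a summand of the direct image attached to the smooth family $\X_N\to T$ and the map $\X_N\to\X\to A/A_0$. It is elementary by (i). A morphism $T\to A/A_0$ lifts to $A$ over a cover of $T$, so $P$ is elementary.
\end{proof}

\section{Towers}\label{sec: towers}

A subvariety $V$ of an abelian variety is of general type if and only if its stabiliser is finite. In that case, the translates of non-zero abelian subvarieties which lie in $V$ are all contained in a proper closed subset $V^{\mathrm{sp}}$ \cite{Kaw}.

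\begin{lem}\label{lem: fixed}
In the setting of Theorem \ref{thm: rigid}, suppose that $\X$ is connected, that $\pi$ has connected fibres, and that $\alpha(X_t)$ is of general type for general $t$.
\begin{enumerate}
\item The general $\alpha(X_t)$ are translates of one another.
\item If they are all equal to $V$, then $R(\alpha,\pi)_*\C$ has locally constant cohomology on $U\times T$ for some dense open set $U\subset V$.
\end{enumerate}
\end{lem}

\begin{proof}
The intersection complex of the image of $(\alpha,\pi)$ is a summand of the direct image. By (V3), its general fibre has non-zero Euler characteristic. So it is elementary, which gives (1).

For (2), let $P$ be any simple summand, and let $t$ be a general point of the image of its support in $T$. If $P|_{A\times\{t\}}$ has Euler characteristic zero, then $P$ is supported in $V^{\mathrm{sp}}\times T$, by (V3). Otherwise $R\pr_{T*}P$ is non-zero. Its cohomology is locally constant, so the support of $P$ dominates $T$, and $P$ is elementary. Consider one of its summands \eqref{eq: elementary}. By Lemma \ref{lem: Faltings} (2), the closure of $a(T)$ is a translate of an abelian subvariety. So either the summand is supported over $V^{\mathrm{sp}}$, or $a$ is constant. In both cases it is locally constant over a dense open subset of $V$.
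\end{proof}

\begin{thm}\label{thm: towers}
Let $T$ be arithmetically dense, and let $\X\to T$ be smooth and projective with connected fibres. If $X_t$ satisfies {\rm (T)} for a Zariski dense set of $t$, then the general fibres are birational to each other.
\end{thm}

\begin{proof}
We allow ourselves to pass to covers of $T$ and to replace $\X$ by dense open subsets. Consider projective surjective morphisms
$$g:\X\longrightarrow Y\times T$$
over $T$, with $Y$ smooth and connected, such that the $R^ig_*\C$ are local systems. There is one for which $Y$ is a point.

The Stein factorisation of $g$ is \'etale over $Y\times T$, so it has the form $Y'\times T$ after passing to a cover. We may therefore assume that $g$ has connected fibres. If their dimension is zero, then $X_t$ is birational to $Y$ for general $t$, and we are done. Otherwise we construct another such morphism with a base of larger dimension. This proves the theorem by induction.

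The relative Albanese scheme of $g$ extends from the smooth locus to $Y\times T$. By Lemma \ref{lem: Faltings} (1), we may assume that it is pulled back from an abelian scheme $\A\to Y$. The Albanese torsor of the generic fibre has finite order, so there is a $Y$-morphism $\alpha:\X\to\A$ which is a multiple of the Albanese morphism on general fibres. Condition (T), for one sufficiently general $t$, shows that the Albanese morphism of some smooth fibre of $g$ is not surjective. The same then holds for all smooth fibres, since the irregularity and the Albanese dimension are constant in smooth families.

The connected stabiliser of the image of the generic fibre corresponds to a sub-local system of $H_1(\A)$, so it is pulled back from $Y$. Divide $\A$ by it. The images $V_{y,t}\subset\A_y$ of the general fibres of $g$ are now of general type and of positive dimension.

For general $y\in Y(\Qb)$, the variety $\X_y$ is smooth, and $\X_y\to T$ is cohomologically smooth by proper base change. Fix a general $t_0\in T(\Qb)$. By Lemma \ref{lem: fixed} (1), $V_{y,t}$ is a translate of $V_{y,t_0}$ for general $(y,t)$. Shrink $Y$, and divide $\A$ by the finite stabiliser of $V_{y,t_0}$. The translation vector then defines a rational section of $\A$ over $Y\times T$, which is regular. After subtracting it from $\alpha$, the image of $\X\to\A\times T$ is $Y_1\times T$ for a subvariety $Y_1\subset\A$ with $\dim Y_1>\dim Y$.

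Let $\Xi\subset Y_1\times T$ be the closed set where the direct image of $\C$ is not locally constant. By generic topological triviality over $Y$, its fibre $\Xi_y$ is the corresponding locus for $\X_y$ when $y$ is general. By Lemma \ref{lem: fixed} (2), $\Xi$ does not dominate $Y_1$. Replacing $Y_1$ by a smooth dense open subset which avoids the image of $\Xi$, we obtain the required morphism.
\end{proof}

\section{Varieties whose Albanese fibres are curves}\label{sec: curves}

\begin{thm}\label{thm: curves}
Let $T$ be arithmetically dense. A smooth projective family $\X\to T$ of canonically polarised varieties satisfying {\rm (C)} is isotrivial.
\end{thm}

As in \S\ref{sec: towers}, after passing to a cover we have a morphism $\alpha:\X\to A$ which is a multiple of the Albanese morphism on each $X_t$. Let $e\in\{0,1\}$ be the dimension of its general fibres on $X_t$. When $e=1$, their components are curves of genus at least two.

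\subsection{Descent to an abelian variety}
Apply Theorem \ref{thm: rigid} (ii) to the intersection complex of the image of $(\alpha,\pi)$. After translating $\alpha$, we may assume that $\alpha(X_t)=Y$ is independent of $t$. This holds for every $t$, since the dimension of the image can be read from the cohomology ring. Let $A_Y$ be the connected stabiliser of $Y$.

Now apply the theorem to the constituents of the local systems $R^0$ and $R^1$ of $\X\to Y\times T$ on its smooth locus. After passing to a cover, they have the form $\tau_{a_i}^*(N_i\boxtimes W_i)$, where the $N_i$ are local systems on a smooth dense open set $U\subset Y$. Normalise the $a_i$ to vanish at a fixed point of $T(\Qb)$. They then take values in $A_Y$ and are defined over $\Qb$.

For the constituents of $R^0$, the $W_i$ have finite monodromy, and we may assume that they are trivial. For those of $R^1$, Galois conjugate constituents admit the same $a_i$. So each isotypic component of the rational local system $R^1$ becomes a local system on $U\times T$ after translation by one of the $a_i$. It comes from an isogeny factor of the relative Jacobian, to which Lemma \ref{lem: Faltings} (1) applies. After passing to a cover, the relative Jacobian is therefore isogenous to a product of pullbacks of abelian schemes on $U$ under maps $(y,t)\mapsto y+a_i(t)$.

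By Lemma \ref{lem: Faltings} (2), the image of $(a_i)_i$ is dense in an abelian variety. Replacing it by an isogenous one, we obtain a dominant morphism $b:T\to B$ which is surjective on fundamental groups, and through which the $a_i$ factor as homomorphisms $B\to A_Y$. Set
$$\ell_i(y,\beta)=y+a_i(\beta)\ ,\qquad Z=\bigcap_i\ell_i^{-1}(U)\subset Y\times B\ ,\qquad Z_T=Z\times_BT\ .$$
The morphism $Z\to B$ is smooth and surjective with connected fibres. So for general $\beta$ the sequence $\pi_1(Z_\beta)\to\pi_1(Z)\to\pi_1(B)\to1$ is exact \cite[Lemma 1.5]{Nori}, and $\pi_1(Z_T)\to\pi_1(Z)$ is surjective.

Since $R^0$ is pulled back from $Z$, the Stein factorisation of $\X\to Y\times T$ is generically the pullback $\W_T$ of a finite \'etale cover $\W\to Z$. Suppose that $e=1$. The Jacobian over $\W_T$ is an isogeny factor of an abelian scheme pulled back from $\W$. By the surjectivity of $\pi_1(\W_T)\to\pi_1(\W)$, its projector, lattice and polarisation descend. So it is the pullback of a principally polarised abelian scheme $\mathbf J$ on $\W$. The direct image of $H_1(\mathbf J,\Q)$ on $Z$ is a sum of pullbacks under the $\ell_i$ of variations of Hodge structure on $U$.

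We use Torelli's theorem over an arbitrary field \cite{Ser}. A principally polarised abelian variety which is geometrically a Jacobian is the twist of the Jacobian of a curve by a quadratic character $\eps$. For hyperelliptic curves one takes $\eps=1$, and the pair formed by the curve and $\eps$ is then always unique. We obtain a curve $\mathbf C$ over $\Qb(\W)$ with
$$\operatorname{Jac}\mathbf C\simeq\mathbf J\otimes\eps\ .$$
By uniqueness, $\eps$ is trivial over $\Qb(\W_T)$, and there $\mathbf C$ becomes the generic fibre of $\X$. The generic fibre of $\W\to B$ is geometrically connected, so $\eps$ comes from an extension of $\Qb(B)$ inside $\Qb(T)$. If $e=0$ we set $\eps=1$.

Let $\mathbf X$ be the canonical model over $\Qb(B)$ of $\W$ if $e=0$, and of $\mathbf C$ if $e=1$. Its pullback to $\Qb(T)$ is the generic fibre of $\X\to T$, so it is smooth and canonically polarised.

\subsection{Reduction along divisors}

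\begin{lem}\label{lem: reduction}
The variety $\mathbf X$ has potentially good reduction along every prime divisor $D$ of $B$. If $\eps$ is unramified along $D$, it has good reduction. Otherwise, the reduction of $\mathbf C$ over the generic point of $Y\times D$ is smooth and hyperelliptic.
\end{lem}

\begin{proof}
Consider a trait mapping to $B$ whose generic point lifts to $T$, and let $\beta$ be the image of its closed point. Suppose that the pullback of $\X$ has a smooth canonically polarised model, with special fibre $X_0$. The map $\alpha$ extends to this model. The map $X_0\to Y$ is surjective, and hence generically smooth. Over the generic point of $Y$, its Stein factorisation and its Jacobian are therefore $\W_\beta$ and $\mathbf J_\beta$. By Torelli's theorem, $X_0$ is determined by $\beta$.

Let $\mathcal M$ be the coarse moduli space of canonically polarised varieties \cite{Vie}, and let $B^\circ$ be the closure of the image of $T$ in $B\times\mathcal M$. We have just shown that $B^\circ\to B$ is injective. By Zariski's main theorem it is an open immersion. Its image contains $b(T)$, so by Lemma \ref{lem: Faltings} (3) it contains the generic point of $D$. This proves the first claim.

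By uniqueness of the smooth model \cite{MM}, the inertia group at $D$ acts on $X_0$ over $Y$. It acts trivially on $\W_\beta$, and through $\eps$ on the Jacobian. Automorphisms of a curve of genus at least two act faithfully on its Jacobian. So if $\eps$ is unramified, the action on $X_0$ is trivial and the model descends. Otherwise some automorphism of the curve acts as $-1$, and the curve is hyperelliptic.
\end{proof}

\subsection{The quadratic character is unramified}
A family of smooth curves $C$ of genus at least three has an admissible normal function $\nu$, attached to the Ceresa cycle $C-C^-$ in the Jacobian. It takes values in the intermediate Jacobian of the primitive quotient $\Lambda^3_0H_1(C)$, twisted to have weight $-1$ \cite{Hain}. The next lemma rests on a computation which goes back to Harris \cite{Har} and Collino--Pirola \cite{CP}. We include a proof because we need it at every hyperelliptic curve.

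\begin{lem}\label{lem: Harris}
If $\nu$ is torsion on a family of smooth curves over a disc whose central fibre is hyperelliptic, then all the fibres are hyperelliptic.
\end{lem}

\begin{proof}
On Teichm\"uller space, $\nu$ is a smooth map to a fixed real torus, and it is locally constant on the hyperelliptic locus. By the implicit function theorem, it suffices to show that at a hyperelliptic curve $C$ its differential is injective on the anti-invariant part of $H^1(C,T_C)$.

Along such a direction $\xi$, the Jacobian is constant to first order. The embedded curve then moves along a holomorphic normal vector field $v$, whose image in $H^1(C,T_C)$ is $\xi$. For holomorphic one-forms $\omega_1,\omega_2,\omega_3$, the derivative of the Abel--Jacobi image of $C-C^-$ takes the value
$$2\int_C\big(\omega_1(v)\,\omega_2-\omega_2(v)\,\omega_1\big)\wedge\overline{\omega}_3$$
on $\omega_1\wedge\omega_2\wedge\overline\omega_3$. Translations of $C$ account for the non-primitive part. So if $d\nu(\xi)=0$, we may change $v$ by a constant vector field so that all these integrals vanish. The holomorphic forms $\omega_1(v)\omega_2-\omega_2(v)\omega_1$ are then zero. This means that $v$ is tangent to $C$, so $\xi=0$.
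\end{proof}

We also need two properties of an admissible normal function with values in a polarised variation $\mathbb V$ of weight $-1$ \cite{Hain, Sai}. First, its class in $H^1(\mathbb V_\Q)$ \emph{has no residues}: it vanishes on every small punctured disc in an algebraic curve, because the $H^1$ of such a disc has positive weights. The class therefore extends across every divisor along which the coefficients are unramified. Second, if this class and $H^0(\mathbb V_\Q)$ both vanish, the normal function is torsion.

\begin{prop}\label{prop: eps}
The character $\eps$ is unramified on $B$.
\end{prop}

\begin{proof}
Suppose that its branch divisor $D$ is non-empty, so that $\mathbf C$ is not hyperelliptic. For an isogeny $B'\to B$, let $\widetilde B'$ be a smooth projective model of the double cover of $B'$ defined by $\eps$. It is dominated by a cover of $T$, so its Albanese morphism is surjective by Lemma \ref{lem: Faltings} (2). Hence
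\begin{equation}\label{eq: no forms}
H^1(\widetilde B',\C)\ \hbox{ has no anti-invariant part.}
\end{equation}

Restrict everything to $O\times B$, where $O\simeq A_Y$ is a general orbit in $Y$. We shall show that the class of the Ceresa normal function of $\mathbf C$ vanishes there. Its coefficients $\Lambda^3_0H_1(\mathbf J)\otimes\eps$ have monodromy $-1$ around $D$, so they have no invariants, and the normal function will be torsion. On a disc which meets $D$ at a general point, this contradicts Lemmas \ref{lem: reduction} and \ref{lem: Harris}.

Push the class forward from $\W$ to $O\times B$. Its components are classes $\kappa$ without residues, with coefficients of the form
$$\N\otimes\eps\ ,\qquad\N=\ell_1^*N_1\otimes\ell_2^*N_2\otimes\ell_3^*N_3\ ,$$
after renumbering. Let $\Delta_k\subset O$ be the ramification divisor of $N_k$, and let $H=\bigcup\ell_k^{-1}(\Delta_k)$. Then $\kappa$ is defined on the complement of $H\cup(O\times D)$.

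\smallskip\noindent\emph{Step 1: choice of a point $\beta_0\in D$.}
Two components of $H$ have the same fibre over $\beta$ exactly when $\beta$ lies in a certain coset of a closed subgroup of $B$, which may be empty. Suppose that some component of $D$ is not a translate of an abelian subvariety. We then take for $\beta_0$ a general point of it, so that distinct components of $H$ have distinct fibres over $\beta_0$.

Otherwise all components of $D$ are translates of abelian subvarieties. They are not all parallel. If they were, then after an isogeny $\eps$ would come from a ramified double cover of an elliptic curve, contrary to \eqref{eq: no forms}. We take for $\beta_0$ a point where two of them meet. They meet transversally.

\smallskip\noindent\emph{Step 2: local vanishing.}
Let $C\subset O$ be a general complete intersection curve. Take small discs $\delta\subset C$ around the points of $C\cap H_{\beta_0}$, and a small ball $V$ around $\beta_0$. In a coordinate $z$ on $\delta$, the divisor $H\cap(\delta\times V)$ is a union of at most three graphs $z=f_k(\beta)$.

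For distinct graphs we have $d(f_k-f_{k'})\neq0$ at $\beta_0$. Otherwise the image of $a_k-a_{k'}$ would be tangent to a component of $H_{\beta_0}$ at a general point. It would then stabilise that component, and the two graphs would coincide.

We claim that $\kappa$ vanishes on $\delta\setminus H_\beta$ for general $\beta\in V$. These restrictions form a flat section of $\mathcal R\otimes\eps$, where $\mathcal R$ is a local system on the complement in $V$ of the smooth hypersurfaces $f_k=f_{k'}$. If some branch of $D$ at $\beta_0$ is not one of these hypersurfaces, the monodromy around it is $-1$, and the section is zero.

In the remaining case, $D$ has two transversal branches, say $f_1=f_2$ and $f_2=f_3$. The functions $x_k=z-f_k$ are then part of a coordinate system, and $D$ is defined by $(x_1-x_2)(x_2-x_3)$ or by $(x_1-x_2)(x_2-x_3)(x_1-x_3)$. The local complement of $H\cup D$ is homotopy equivalent to the complement of the corresponding hyperplanes in $\C^3$, and $\N$ is ramified only along $x_1x_2x_3=0$. We show that $H^1$ of $\N\otimes\eps$ vanishes there.

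Project to the $(x_1,x_2)$-plane. The monodromy around $x_3=x_2$ is $-1$, so $R^0=0$, and the group in question is $H^0$ of $R^1$. As $x_1$ turns around $x_2$, the only punctures of the fibre which can collide are $x_3=x_1$ and $x_3=x_2$. The rank one system $(x_3-x_1)^{1/2}(x_3-x_2)^{1/2}$ is homogeneous of integer degree, so this collision contributes a unipotent monodromy. The factor $(x_1-x_2)^{1/2}$ contributes $-1$. Hence $R^1$ has no invariants, and the claim follows.

\smallskip\noindent\emph{Step 3: conclusion.}
By Step 2 and excision, the restriction of $\kappa$ to $C\setminus H_\beta$ comes from the cohomology of $C\setminus\bigcup\delta$ relative to its boundary. With coefficients in $\N$, this group is constant on $V$, while $\eps$ is ramified. So the restriction vanishes. By the Lefschetz hyperplane theorem, $\kappa$ vanishes on the general fibre $O\setminus H_\beta$.

It follows that $\kappa$ is pulled back from a class without residues on a dense open subset of $B$. Its coefficients are $\N_0\otimes\eps$, where $\N_0$ is the direct summand of $\N$ formed by the invariants along the fibres. Since $H$ has no vertical component, $\N_0$ extends to $B$. It is a polarisable integral variation of Hodge structure with abelian monodromy, so its monodromy is finite \cite[4.2.8]{Del}. Let $B'\to B$ be an isogeny which trivialises it. The class extends to $\widetilde B'$ and is anti-invariant, so it is zero by \eqref{eq: no forms}.
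\end{proof}

\subsection{Proof of Theorem \ref{thm: curves}}
By Lemma \ref{lem: reduction} and Proposition \ref{prop: eps}, $\mathbf X$ extends to a smooth canonically polarised family over an open set $B_1\subset B$ whose complement has codimension at least two. By \cite[Theorem 1.4]{VZ}, on a log smooth compactification of $B_1$, some symmetric power of the logarithmic cotangent bundle contains an invertible sheaf whose Iitaka dimension is at least the variation of the family.

The sections of a power of this sheaf restrict to symmetric differentials on $B_1$. These extend to $B$, where they are translation invariant. They are proportional at a general point, and hence proportional over $\C$. The variation is therefore zero. So $\mathbf X$ is isotrivial, and so is $\X\to T$. \qed

\begin{thebibliography}{JKLM25}

\bibitem[BT19]{BT} B.~Bakker and J.~Tsimerman. The Ax--Schanuel conjecture for variations of Hodge structures. {\em Invent. Math.}, 217, 2019.

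\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne. Faisceaux pervers. {\em Ast\'erisque}, 100, 1982.

\bibitem[Bog80]{Bog} F.~Bogomolov. Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques. {\em C. R. Acad. Sci. Paris}, 290, 1980.

\bibitem[BT71]{BoT} A.~Borel and J.~Tits. \'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I. {\em Invent. Math.}, 12, 1971.

\bibitem[CP95]{CP} A.~Collino and G.~P. Pirola. The Griffiths infinitesimal invariant for a curve in its Jacobian. {\em Duke Math. J.}, 78, 1995.

\bibitem[Del71]{Del} P.~Deligne. Th\'eorie de Hodge II. {\em Publ. Math. IH\'ES}, 40, 1971.

\bibitem[Eke88]{Eke} T.~Ekedahl. Canonical models of surfaces of general type in positive characteristic. {\em Publ. Math. IH\'ES}, 67, 1988.

\bibitem[Fal83]{Fal83} G.~Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. {\em Invent. Math.}, 73, 1983.

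\bibitem[Fal91]{Fal91} G.~Faltings. Diophantine approximation on abelian varieties. {\em Ann. of Math.}, 133, 1991.

\bibitem[Fal94]{Fal94} G.~Faltings. The general case of S.~Lang's conjecture. In {\em Barsotti Symposium in Algebraic Geometry}. Academic Press, 1994.

\bibitem[Gro66]{Gro} A.~Grothendieck. Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens. {\em Invent. Math.}, 2, 1966.

\bibitem[Hai95]{Hain} R.~Hain. Torelli groups and geometry of moduli spaces of curves. In {\em Current Topics in Complex Algebraic Geometry}, MSRI Publ. 28, 1995.

\bibitem[Har83]{Har} B.~Harris. Harmonic volumes. {\em Acta Math.}, 150, 1983.

\bibitem[Jav15]{Jav} A.~Javanpeykar. N\'eron models and the arithmetic Shafarevich conjecture for certain canonically polarized varieties. {\em Bull. Lond. Math. Soc.}, 47, 2015.

\bibitem[JKLM25]{JKLM} A.~Javanpeykar, T.~Kr\"amer, C.~Lehn, and M.~Maculan. The monodromy of families of subvarieties on abelian varieties. {\em Duke Math. J.}, 174, 2025.

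\bibitem[JL17]{JL} A.~Javanpeykar and D.~Loughran. Complete intersections: moduli, Torelli, and good reduction. {\em Math. Ann.}, 368, 2017.

\bibitem[Kaw80]{Kaw} Y.~Kawamata. On Bloch's conjecture. {\em Invent. Math.}, 57, 1980.

\bibitem[KM23]{KM1} T.~Kr\"amer and M.~Maculan. Arithmetic finiteness of very irregular varieties. arXiv:2310.08485.

\bibitem[KM25]{KM2} T.~Kr\"amer and M.~Maculan. The Shafarevich conjecture for varieties with globally generated cotangent. arXiv:2503.20570.

\bibitem[KW15]{KW} T.~Kr\"amer and R.~Weissauer. Vanishing theorems for constructible sheaves on abelian varieties. {\em J. Algebraic Geom.}, 24, 2015.

\bibitem[LS25]{LS} B.~Lawrence and W.~Sawin. The Shafarevich conjecture for hypersurfaces in abelian varieties. {\em Ann. of Math.}, 202, 2025.

\bibitem[LV20]{LV} B.~Lawrence and A.~Venkatesh. Diophantine problems and $p$-adic period mappings. {\em Invent. Math.}, 221, 2020.

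\bibitem[MM64]{MM} T.~Matsusaka and D.~Mumford. Two fundamental theorems on deformations of polarized varieties. {\em Amer. J. Math.}, 86, 1964.

\bibitem[Moo24]{Moon} Y.~S. Moon. A note on purity of crystalline local systems. {\em Doc. Math.}, 29, 2024.

\bibitem[NT19]{NT} I.~Nagamachi and T.~Takamatsu. The Shafarevich conjecture and some extension theorems for proper hyperbolic polycurves. arXiv:1911.01022.

\bibitem[Nor83]{Nori} M.~Nori. Zariski's conjecture and related problems. {\em Ann. Sci. \'Ecole Norm. Sup.}, 16, 1983.

\bibitem[Sai96]{Sai} M.~Saito. Admissible normal functions. {\em J. Algebraic Geom.}, 5, 1996.

\bibitem[Sch15]{Sch} C.~Schnell. Holonomic D-modules on abelian varieties. {\em Publ. Math. IH\'ES}, 121, 2015.

\bibitem[Sch13]{Scholze} P.~Scholze. $p$-adic Hodge theory for rigid-analytic varieties. {\em Forum Math. Pi}, 1, 2013.

\bibitem[Ser01]{Ser} J.-P. Serre. Appendix to K.~Lauter, Geometric methods for improving the upper bounds on the number of rational points on algebraic curves over finite fields. {\em J. Algebraic Geom.}, 10, 2001.

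\bibitem[TT19]{TT} F.~Tan and J.~Tong. Crystalline comparison isomorphisms in $p$-adic Hodge theory: the absolutely unramified case. {\em Algebra Number Theory}, 13, 2019.

\bibitem[Vie95]{Vie} E.~Viehweg. {\em Quasi-projective Moduli for Polarized Manifolds}. Springer, 1995.

\bibitem[VZ02]{VZ} E.~Viehweg and K.~Zuo. Base spaces of non-isotrivial families of smooth minimal models. In {\em Complex Geometry (G\"ottingen, 2000)}. Springer, 2002.

\end{thebibliography}
\end{document}
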